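\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\Gcd}{Gcd}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\Or}{Or}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator*{\hocolim}{hocolim}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\Fin}{\mathcal{F}in}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}

\begin{document}

\title[A Maschke theorem for infinite groups]{A Maschke theorem for infinite groups and the isomorphism conjecture for periodic cyclic homology}
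\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Maschke's theorem to arbitrary groups, in characteristic zero. It follows that a group of type $\FP_\infty$ has finite rational cohomological dimension as soon as it has periodic cohomology, finite Gorenstein dimension or finite asymptotic dimension. In particular, type $\FP$ over $\bbQ$ is a quasi-isometry invariant and passes to quotients by normal subgroups of type $\FP$. We deduce Burghelea's conjecture on periodic cyclic homology for all groups of finite rational dimension whose centralizers are of type $\FP_\infty$.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Isomorphism conjectures}
Throughout, $k$ is a field of characteristic zero. Let $G$ be a group and $\mathcal F$ a family of subgroups. Following Davis and L\"uck~\cite{DL}, an invariant $E$ of $k$-linear categories yields a functor on the orbit category of $G$, and hence an assembly map
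\begin{equation}\label{eq:ass}
\hocolim_{\Or(G,\mathcal F)}E\longrightarrow E(kG)\,.
\end{equation}
Balmer and Tabuada~\cite{BT} showed that one such map, with values in non-commutative motives, controls~\eqref{eq:ass} for every additive invariant. Their invariants are required to preserve filtered homotopy colimits. Periodic cyclic homology $HP$ does not, so it escapes their theorem.

The isomorphism conjecture for $HP$ goes back to Burghelea~\cite{Bu}. The cyclic homology of $kG$ is a sum over conjugacy classes. An element $g$ of infinite order, with centralizer $Z_g$, contributes $H_*(Z_g/\langle g\rangle;k)$. Burghelea conjectured that these summands disappear in $HP$ when $G$ has a finite classifying space. This has been verified for many classes of groups, by using their particular structure; see~\cite{Eck,Ji,Em,EM}. The difficulty is already present when $g$ is central. The quotient by $g$ then has periodic cohomology in high degrees, and one has to show that this cohomology is zero.

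Recall that a module is \emph{of type $\FP_n$} if it has a projective resolution which is finitely generated in degrees $\le n$, and \emph{of type $\FP$} if it has a finite resolution by finitely generated projectives. Applied to a group, these terms refer to the trivial $kG$-module $k$. We write $\cd_kG$ for the projective dimension of $k$. Two questions arise.

\medbreak
\noindent\textbf{Question A\,:} \textit{If $\Gamma$ is of type $\FP$ and $g\in\Gamma$ is central of infinite order, is $\cd_k(\Gamma/\langle g\rangle)$ finite\,?}
\medbreak
\noindent\textbf{Question B\,:} \textit{Is there a property of all group algebras that forces such finiteness\,?}
\medbreak

The answer to both is yes. We begin with the second.

\subsection{A Maschke theorem}
Tensor products are taken over $k$ and carry the diagonal action.

\begin{theorem}[see \S\,\ref{se:maschke}]\label{thm:main}
Let $G$ be any group and $M$ a finitely generated $kG$-module. Suppose that there is an exact sequence of $kG$-modules
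\[
0\longrightarrow M\overset{i}{\longrightarrow}E\overset{p}{\longrightarrow}N\otimes M\longrightarrow0
\]
in which $i$ factors through a projective module. Then $M$ is projective.
\end{theorem}

The modules $E$ and $N$ are arbitrary. If $A$ has a non-zero invariant vector, that is, if $k\subset A$, we may take $E=A\otimes M$ and $N=A/k$.

\begin{corollary}\label{cor:maschke}
Let $M$ be a finitely generated $kG$-module. If $A\otimes M$ is projective for some module $A$ with $A^G\neq0$, then $M$ is projective.
\end{corollary}

For $G$ finite and $A=kG$ this is Maschke's theorem. For $G$ infinite the hypothesis $A^G\ne0$ cannot be dropped, since $kG\otimes M$ is always free. When $M$ is known to have finite projective dimension, Theorem~\ref{thm:main} is an exercise in dimension shifting. Its content is that nothing of the sort has to be known in advance.

\subsection{Finiteness theorems}
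A group of type $\FP_\infty$ may have infinite rational dimension; Thompson's group $F$ is an example~\cite{BG}. Each of the following weak forms of finite dimensionality rules this out.

\begin{theorem}[see \S\,\ref{se:finite}]\label{thm:dim}
Let $G$ be a group of type $\FP_\infty$ over $k$ and let $d\ge0$. Each of the following conditions implies $\cd_kG\le d$.
\begin{enumerate}
\item Some $kG$-module $A$ with $A^G\ne0$ has projective dimension at most $d$. This holds if the Gorenstein dimension $\Gcd_\bbZ G$ is at most $d$.
\item For some $r\ge1$, the functors $H^{d+1}(G;-)$ and $H^{d+r+1}(G;-)$ on $kG$-modules are isomorphic.
\item $G$ embeds coarsely into a countable group $H$ with $\cd_kH\le d$.
\item $G$ has asymptotic dimension at most $d$.
\end{enumerate}
In particular, being of type $\FP$ over $k$ is a quasi-isometry invariant.
\end{theorem}

Parts (1) and (2) settle, rationally and for groups of type $\FP_\infty$, the conjectures that a torsion-free group with finite Gorenstein dimension, or with periodic cohomology after some steps, has finite cohomological dimension~\cite{Ta,BDT}. No hypothesis on torsion is needed in characteristic zero. Results of this kind were known within Kropholler's hierarchy~\cite{Kr,CK,MTa}, by induction over actions on finite-dimensional contractible complexes. Sauer~\cite{Sa} proved (3) under the assumption that $\cd_kG$ is finite or that $G$ is amenable. For (4) under the assumption that $G$ is of type $\FP$, see Dranishnikov~\cite{Dr}.

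In the next theorem even the type $\FP_\infty$ is part of the conclusion.

\begin{theorem}[see \S\,\ref{sub:homology}]\label{thm:homology}
Let $G$ be a group.
\begin{enumerate}
\item If $G$ acts properly and cocompactly on a connected $G$-CW-complex $X$ with $\dim_kH_*(X;k)<\infty$, then $G$ is of type $\FP$.
\item If $G=\Gamma/\Lambda$, where $\Gamma$ is of type $\FP$ and $\dim_kH_*(\Lambda;k)<\infty$, then $G$ is of type $\FP$. Moreover $\cd_kG\le\cd_k\Gamma-t$, where $t$ is the top degree of $H_*(\Lambda;k)$.
\item If $G$ is the fundamental group of a closed connected manifold whose universal cover has finite-dimensional homology over $k$, then $G$ is a Poincar\'e duality group over $k$.
\end{enumerate}
\end{theorem}

Part (1) applies for instance to cocompact actions on $S^n\times\bbR^m$, where the finiteness of the dimension of the acting group is an old problem; see~\cite{MTa,AS,Pe}. Part (2) answers Question~A. Low-dimensional cases of it are due to Bieri~\cite{Bi} and Bowditch~\cite{Bow}.

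\subsection{Periodic cyclic homology}
Let $\Fin$ be the family of finite subgroups.

\begin{theorem}[see \S\,\ref{se:HP}]\label{thm:HP}
Let $G$ be a group with $\cd_kG<\infty$. Suppose that the centralizer of each element of infinite order is of type $\FP_\infty$ over $k$, or is a directed union of such groups. Then the assembly map~\eqref{eq:ass} for $HP$ and $\Fin$ is an equivalence, and
\[
HP_i(kG)\;\cong\bigoplus_{[g]\ \text{of finite order}}\ \bigoplus_{j\in\bbZ}H_{i+2j}(Z_g;k)\,.
\]
\end{theorem}

Semihyperbolic groups and the centralizers of their elements are of type $\FP_\infty$~\cite{AB}. So Burghelea's conjecture holds for every semihyperbolic group, and in particular every biautomatic group, which has finite rational dimension or finite asymptotic dimension.

\begin{remark}[Limitations]
We do not prove Burghelea's conjecture in full: the hypothesis on centralizers remains. It comes from the finite generation of $M$ in Theorem~\ref{thm:main}, which our proof uses in an essential way. Nor do we obtain the integral forms of the conjectures in~\cite{Ta,BDT}, because the proof averages over a probability measure. We do obtain them for groups of type $\FP_\infty$ after inverting a single integer; see Remark~\ref{rem:integral}.
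\end{remark}

\subsection{Method and sources}
The exact sequence in Theorem~\ref{thm:main} lifts a homology class to arbitrarily high degree. Since $M$ is finitely generated, all the lifts are carried by simplices whose consecutive vertices differ by elements of one finite set. We prove in \S\,\ref{se:paths} that such cycles bound in high degrees, for all coefficient modules.

The principle that sparse cycles bound is not ours. As we recall it, a statement of this kind with trivial coefficients, proved with separators in the manner of Papasoglu~\cite{Pa}, is the geometric core of OpenAI's work on the Bass trace conjecture~\cite{OAI}. We do not use that work. Our proof combines clustering by random shifts~\cite{MPX}, weights of the type used by Besson, Courtois and Gallot~\cite{BCG}, and the algorithm of Moser and Tardos~\cite{MT}. The invariant form of the Lov\'asz Local Lemma that we need is known (see Bernshteyn~\cite{Ber}); Appendix~\ref{app} gives a short derivation.

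\section{Cycles supported on paths}\label{se:paths}

\subsection{The vanishing theorem}
Let $C_n=k[G^{n+1}]$, with the diagonal action and the usual boundary. Thus $C_\bullet$ is a free resolution of $k$, and $H_*(G;V)$ is the homology of
\[
C_\bullet(G;V):=(C_\bullet\otimes V)_G\,.
\]
Let $S\subset G$ be finite and symmetric, with $1\in S$. A tuple $(x_0,\dots,x_n)$ is an \emph{$S$-path of length $n$} if $x_{j-1}^{-1}x_j\in S$ for $1\le j\le n$. A chain is \emph{supported on $S$-paths} if it is a sum of terms $\sigma\otimes v$ in which $\sigma$ is an $S$-path.

\begin{theorem}\label{thm:paths}
Let $q\ge\max(2,|S|)$, put $\lambda=12\log q$, and let $n\ge(2e\lambda q^{13})^2$. For every $kG$-module $V$, every cycle in $C_n(G;V)$ supported on $S$-paths is a boundary.
\end{theorem}

Such a cycle comes from a cycle for the subgroup generated by $S$. So we may assume that $S$ generates $G$. Let $d$ be the left-invariant word metric. Its balls $B(x,r)$ have at most $q^r$ elements. For the rest of this section, \emph{path} means $S$-path of length $n$.

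Let $K_\bullet\subset C_\bullet$ be the subcomplex spanned by the paths and all their faces. It is free over $kG$, and a direct summand of $C_\bullet$ in each degree.

\begin{proposition}\label{prop:phi}
There is an equivariant chain map $\phi:K_\bullet\to C_\bullet$ which preserves the augmentation and vanishes in degree $n$.
\end{proposition}

This implies the theorem. Indeed, $C_\bullet$ is a resolution, so $\phi$ is equivariantly homotopic to the inclusion. Hence $H_n((K_\bullet\otimes V)_G)\to H_n(G;V)$ is zero.

It is enough to prove the proposition for $k=\bbR$. Applying a $\bbQ$-linear retraction $\bbR\to\bbQ$ to the coefficients gives it for $\bbQ$, and extension of scalars gives it for $k$.

\subsection{Scores and ties}
A \emph{labelling} is an element $\omega\in\bbR^G$. The group acts on labellings by $(g\omega)_y=\omega_{g^{-1}y}$. Given a finitely supported probability measure $\mu$ on $G$, define the \emph{score} of $y\in G$ by
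\[
s_y(\omega,\mu)=\omega_y-\lambda\sum_{x}\mu(x)\,d(y,x)\,.
\]
Then $s_{gy}(g\omega,g\mu)=s_y(\omega,\mu)$. A tuple $\tau=(x_0,\dots,x_j)$ defines an affine map $t\mapsto\sum t_i\delta_{x_i}$ on the standard simplex $\Delta^j$. We say that the measures in its image \emph{lie on} $\tau$.

Let $\bbP$ be the product measure on $\bbR^G$ for which $\bbP(\omega_y\le a)=\exp(-e^{-a})$.

\begin{lemma}\label{lem:ties}
Let $\sigma=(x_0,\dots,x_n)$ be a path and $Y\subset G$ a finite set. Consider the event that, for some $\mu$ lying on $\sigma$, the maximum of $s_y(\omega,\mu)$ over $y\in Y$ is attained at $n+1$ or more points. Its probability is at most $(2\lambda\sqrt n)^n/(n+1)!$.
\end{lemma}

\begin{proof}
Use the coordinates $u_j=t_j+\dots+t_n$. They identify $\Delta^n$ with the set $\Delta=\{1\ge u_1\ge\dots\ge u_n\ge0\}$, of volume $1/n!$. The score of $y$ is $\omega_y-\lambda f_y(u)$, where
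\[
f_y(u)=d(y,x_0)+\sum_{j=1}^nu_j\bigl(d(y,x_j)-d(y,x_{j-1})\bigr)\,.
\]
Since $\sigma$ is a path, all partial derivatives of $f_y$ lie in $[-1,1]$.

Fix a subset $I=\{y_0,\dots,y_n\}$ of $Y$ with $n+1$ elements. Consider the affine map
\[
T_I:\bbR\times\Delta\to\bbR^I\,,\qquad (m,u)\mapsto\bigl(m+\lambda f_y(u)\bigr)_{y\in I}\,.
\]
By Hadamard's inequality, its Jacobian satisfies
\[
J_I=\lambda^n\Bigl|\det\bigl(\partial_j(f_{y_i}-f_{y_0})\bigr)_{1\le i,j\le n}\Bigr|\le(2\lambda\sqrt n)^n\,.
\]
The points of $I$ attain the maximum together exactly when, for some $(m,u)$, we have $(\omega_y)_{y\in I}=T_I(m,u)$ and $\omega_y\le m+\lambda f_y(u)$ for all $y\in Y\setminus I$. If $J_I=0$, this has probability zero. Otherwise $T_I$ is injective and we change variables. Put $w_y=e^{-\lambda f_y(u)}$ and $w=\sum_{y\in Y}w_y$. Each $\omega_y$ has density $e^{-a}\exp(-e^{-a})$, so the probability is
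\[
J_I\int_\Delta\int_\bbR\Bigl(\prod_{y\in I}e^{-m}w_y\Bigr)\exp(-e^{-m}w)\,dm\,du
=J_I\,n!\int_\Delta\prod_{y\in I}\frac{w_y}{w}\,du\,.
\]
Finally $\sum_{y\in Y}w_y/w=1$, so the sum over $I$ of the last integrand is at most $1/(n+1)!$.
\end{proof}

\subsection{Good labellings}
Let $\eta\in[0,1]$ and let $\sigma$ be a path starting at $x$. Define $E_\sigma(\eta)$ to be the set of labellings $\omega$ with the following property: for some $\mu$ lying on $\sigma$, at least $n+1$ points $y\in B(x,5n)$ satisfy
\[
s_y(\omega,\mu)\ \ge\max_{y'\in B(x,5n)}s_{y'}(\omega,\mu)-\eta\,.
\]
Since $\Delta^n$ is compact, these sets are closed and decrease to $E_\sigma(0)$ as $\eta\to0$. There are finitely many orbits of paths. By Lemma~\ref{lem:ties} we can therefore fix $\eta>0$ such that, for every path $\sigma$,
\[
\bbP(E_\sigma(\eta))\le\frac{(2\lambda\sqrt n)^n}{n!}\le\Bigl(\frac{2e\lambda}{\sqrt n}\Bigr)^n\le q^{-13n}\,.
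\]
Let $A_x$ be the union of $\{|\omega_x|>\lambda n\}$ and of the sets $E_\sigma(\eta)$, where $\sigma$ runs over the paths starting at $x$. Call $\omega$ \emph{good} if it lies in no $A_x$.

\begin{lemma}\label{lem:good}
There is a $G$-invariant Borel probability measure $\nu$ on $\bbR^G$ which is concentrated on the good labellings.
\end{lemma}

\begin{proof}
We have $A_x=xA_1$, and $A_1$ depends only on the coordinates in $W=B(1,5n)$. At most $q^n$ paths start at $1$, and $\bbP(|\omega_1|>\lambda n)\le2e^{-\lambda n}=2q^{-12n}$. Hence $\bbP(A_1)\le3q^{-12n}$. On the other hand $|WW^{-1}|\le q^{10n}$. Since $3e\,q^{-2n}\le1$, Proposition~\ref{prop:LLL} applies.
\end{proof}

\subsection{The chain map}
\begin{proof}[Proof of Proposition~\ref{prop:phi}]
Let $\omega$ be good, and let $\mu$ lie on a path starting at $x$. The support of $\mu$ is contained in $B(x,n)$. Therefore $s_x(\omega,\mu)\ge-2\lambda n$, whereas $s_y(\omega,\mu)\le-3\lambda n$ for $y\notin B(x,5n)$. So the maximum of the scores over all of $G$ exists, and every $y$ whose score is within $\eta$ of it lies in $B(x,5n)$. Put
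\[
a_y=\max\bigl(0,\ s_y-\max_{y'\in G}s_{y'}+\eta\bigr)\,,\qquad \psi_y=a_y\Big/\sum_{y'\in G}a_{y'}\,.
\]
These are functions of $(\omega,\mu)$ which do not depend on the choice of the path. They satisfy $\psi_{gy}(g\omega,g\mu)=\psi_y(\omega,\mu)$ and $\sum_y\psi_y=1$. Because $\omega$ is good, \emph{at most $n$ of the $\psi_y$ are non-zero at any given $\mu$}.

Let $\tau$ be a $j$-dimensional face of a path, and view the $\psi_y$ as functions on $\Delta^j$. They are continuous, and smooth on each piece of a finite polyhedral subdivision. They vanish for $y$ outside a finite set independent of $\omega$. Their derivatives are bounded independently of $\omega$, since $\sum_ya_y\ge\eta$. Using Whitney's forms, define
\[
\phi^\omega(\tau)=\sum_{y_0,\dots,y_j}\Bigl(\int_{\Delta^j}\psi_{y_0}\,d\psi_{y_1}\wedge\dots\wedge d\psi_{y_j}\Bigr)\,(y_0,\dots,y_j)\ \in C_j\,.
\]
This preserves the augmentation, because $\sum_y\psi_y=1$.

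It is also a chain map. In $\partial\phi^\omega(\tau)$, the terms which omit $y_i$ with $i\ge1$ cancel, because $\sum_yd\psi_y=0$. The terms which omit $y_0$ give $(y_1,\dots,y_j)$ the coefficient
\[
\int_{\Delta^j}d\psi_{y_1}\wedge\dots\wedge d\psi_{y_j}=\int_{\partial\Delta^j}\psi_{y_1}\,d\psi_{y_2}\wedge\dots\wedge d\psi_{y_j}\,,
\]
by Stokes' theorem. This is its coefficient in $\phi^\omega(\partial\tau)$.

Now let $j=n$. On the interior of each piece of the subdivision, at most $n$ of the $\psi_y$ are non-zero, and they add up to $1$. Their differentials span a space of dimension at most $n-1$. Hence $\phi^\omega$ vanishes in degree $n$.

The coefficients of $\phi^\omega(\tau)$ are bounded Borel functions of $\omega$, and $\phi^{g\omega}(g\tau)=g\,\phi^\omega(\tau)$. So $\phi=\int\phi^\omega\,d\nu(\omega)$, with $\nu$ as in Lemma~\ref{lem:good}, has all the required properties.
\end{proof}

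\section{Proof of the Maschke theorem}\label{se:maschke}

We keep the notation of Theorem~\ref{thm:main}. Recall that the tensor product of a projective (resp.\ flat) $kG$-module with any module is projective (resp.\ flat). Recall also that $\Tor^{kG}_n(V,M)=H_n(G;V\otimes M)$, where $V$ is made a right module by inversion.

\subsection{Raising the degree}
Let $\varepsilon:kG\to k$ be the augmentation. The map $\varepsilon\otimes1:kG\otimes E\to E$ is onto, and $i$ factors through a projective. So there is a $kG$-linear map
\[
h:M\to kG\otimes E\qquad\text{with}\qquad(\varepsilon\otimes1)\,h=i\,.
\]
For any module $V$, define $H:C_n(G;V\otimes M)\to C_{n+1}(G;V\otimes E)$ by
\[
H\bigl((x_0,\dots,x_n)\otimes v\otimes m\bigr)=(-1)^{n+1}\sum_\alpha(x_0,\dots,x_n,y_\alpha)\otimes v\otimes e_\alpha\,,
\]
where $h(m)=\sum_\alpha y_\alpha\otimes e_\alpha$ with $y_\alpha\in G$. This is well defined on coinvariants because $h$ is equivariant.

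\begin{lemma}\label{lem:raise}
Let $n\ge1$ and let $z\in C_n(G;V\otimes M)$ be a cycle. Then $z':=p_*Hz$ is a cycle in $C_{n+1}(G;V\otimes N\otimes M)$. If $z'$ is a boundary, so is $z$.
\end{lemma}

\begin{proof}
The boundary formula gives $\partial H+H\partial=i_*$ in degrees $n\ge1$. Hence $\partial Hz=i_*z$. This says that $z'$ is a cycle, and that its class is sent to the class of $z$ by the connecting homomorphism of
\[
0\to V\otimes M\to V\otimes E\to V\otimes N\otimes M\to0\,.\qedhere
\]
\end{proof}

\subsection{Controlling the supports}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $M_0\subset M$ be a finite-dimensional subspace which generates $M$. There is a finite set $T\subset G$ such that
\begin{equation}\label{eq:T}
(1\otimes p)\,h(M_0)\ \subset\sum_{x,y\in T}x\otimes N\otimes yM_0\,.
\end{equation}
Let $n\ge1$ and let $z\in C_n(G;V\otimes M)$ be a cycle. Given finite sets $S,U\subset G$, call a chain \emph{admissible} if it is a sum of terms $(x_0,\dots,x_j)\otimes v\otimes m$ such that $(x_0,\dots,x_j)$ is an $S$-path and $m\in x_juM_0$ for some $u\in U$. Choose first $U\supset T^{-1}T$, and then a symmetric $S\supset UT\cup\{1\}$, both so large that $z$ is admissible.

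The operator $p_*H$ preserves admissibility, whatever the module $V$. Indeed, by~\eqref{eq:T} it sends a term as above to a sum of terms
\[
(x_0,\dots,x_j,x_jux)\otimes(v\otimes v')\otimes m'\,,\qquad x,y\in T,\quad v'\in N,\quad m'\in x_juyM_0\,.
\]
The new step $ux$ lies in $S$, and $m'\in(x_jux)(x^{-1}y)M_0$ with $x^{-1}y\in U$.

Iterating Lemma~\ref{lem:raise}, we obtain cycles
\[
z^{(r)}\in C_{n+r}(G;V\otimes N^{\otimes r}\otimes M)\,,\qquad r\ge0\,,
\]
all supported on $S$-paths for the \emph{same} set $S$. For large $r$, the cycle $z^{(r)}$ is a boundary by Theorem~\ref{thm:paths}. Hence $z$ is a boundary. Thus $H_n(G;V\otimes M)=0$ for all $V$ and all $n\ge1$, which means that $M$ is flat.

It follows that $N\otimes M$ is flat, so $i$ is a pure monomorphism. Since $M$ is finitely generated, $i$ factors through a map $a:M\to F$ with $F$ free of finite rank. Then $a$ is a pure monomorphism too. Its cokernel is flat and finitely presented, hence projective. So $M$ is a direct summand of $F$.
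\end{proof}

\section{Groups of finite dimension}\label{se:finite}

In \S\S\,\ref{sub:inv}--\ref{sub:coarse} we prove Theorem~\ref{thm:dim}. Let $P_\bullet\to k$ be a resolution by finitely generated free $kG$-modules. Put $\Omega^j=\operatorname{coker}(P_{j+1}\to P_j)$. These modules are finitely generated, and $\cd_kG\le d$ if and only if $\Omega^d$ is projective.

\subsection{Invariant vectors}\label{sub:inv}
\begin{proof}[Proof of Theorem~\ref{thm:dim}\,(1)]
The complex $A\otimes P_\bullet$ is a projective resolution of $A$. If $\pd A\le d$, then $A\otimes\Omega^d$ is projective, and Corollary~\ref{cor:maschke} shows that $\Omega^d$ is projective.

Suppose that $\Gcd_\bbZ G\le d$. By~\cite[Thm.~2.7]{BDT} there is a $\bbZ$-split monomorphism $\bbZ\to A_0$ of $\bbZ G$-modules, where $A_0$ is $\bbZ$-free and has projective dimension at most $d$. Take $A=k\otimes_\bbZ A_0$.
\end{proof}

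\subsection{Periodic cohomology}
\begin{proof}[Proof of Theorem~\ref{thm:dim}\,(2)]
The hypothesis says that $\Ext^1(\Omega^d,-)\cong\Ext^1(\Omega^{d+r},-)$. By the theorem of Hilton and Rees~\cite{HR}, the two modules become isomorphic after adding projective summands. As both are finitely generated, the summands can be chosen finitely generated. Put
\[
M=\Omega^{d+1}\oplus\dots\oplus\Omega^{d+r}\,,\qquad M'=\Omega^{d}\oplus\dots\oplus\Omega^{d+r-1}\,.
\]
Then $M\oplus Q\cong M'\oplus Q'$ with $Q$ and $Q'$ finitely generated projective. The resolution provides an exact sequence $0\to M\to F\to M'\to0$ with $F$ free, and so an exact sequence
\[
0\to M\oplus Q\to F\oplus Q\oplus Q'\to M\oplus Q\to0\,.
\]
By Theorem~\ref{thm:main} with $N=k$, the module $M\oplus Q$ is projective. So is its summand $\Omega^d$.
\end{proof}

\subsection{Coarse geometry}\label{sub:coarse}
Let $k^G$ be the module of all functions $G\to k$. The constant functions are invariant. In this subsection groups carry proper, left-invariant, integer-valued metrics, written $\operatorname{dist}$.

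\begin{proof}[Proof of Theorem~\ref{thm:dim}\,(3)]
By part (1) it suffices to show that $\pd k^G\le\cd_kH$. We use a variant of the coupling argument of~\cite{Sa}.

Let $\varphi:G\to H$ be a coarse embedding. Let $\mathcal B$ be the space of functions $G\times H\to k$ on whose support $\operatorname{dist}(\varphi(g),h)$ is bounded. Right translations make $\mathcal B$ a module over $G\times H$.

For $h'\in H$, consider the elements of $\mathcal B$ supported on $\{(g,\varphi(g)h'):g\in G\}$. The space $\mathcal B$ is the direct sum of these subspaces, and $H$ permutes them simply transitively. So $\mathcal B$ is free over $kH$, and summation over $H$ identifies $\mathcal B_H$ with $k^G$.

Next choose $\chi:H\to G$ such that $\varphi\chi(h)$ is a point of $\varphi(G)$ nearest to $h$. If $\operatorname{dist}(\varphi(g),h)\le r$, then $\operatorname{dist}(\varphi(g),\varphi\chi(h))\le2r$, so $\chi(h)^{-1}g$ lies in a finite set depending only on $r$. Hence $\mathcal B$ is also the direct sum, over $g'\in G$, of its subspaces of functions supported on $\{(\chi(h)g',h):h\in H\}$. So $\mathcal B$ is free over $kG$.

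If $R_\bullet$ is a projective resolution of $k$ over $kH$, then $(\mathcal B\otimes R_\bullet)_H$ is therefore a projective resolution of $k^G$ over $kG$, of at most the same length.
\end{proof}

Type $\FP_\infty$ over $k$ is a quasi-isometry invariant~\cite[Ch.~9]{DK}. So the last sentence of Theorem~\ref{thm:dim} follows from part (3).

\begin{proof}[Proof of Theorem~\ref{thm:dim}\,(4)]
Choose equivariant chain maps $\alpha:P_\bullet\to C_\bullet$ and $\gamma:C_\bullet\to P_\bullet$ over the identity of $k$. There is $r$ such that, in degrees $\le d+1$, the image of $\alpha$ involves only tuples of diameter at most $r$. Since $\asdim G\le d$, we can partition $G$ into uniformly bounded sets so that each set of diameter at most $r$ meets at most $d+1$ of them. Let $c:G\to G$ collapse each member of the partition to one of its points.

Let $\rho:C_\bullet\to C_\bullet$ be the map induced by $c$, followed by antisymmetrization. It is a $k$-linear chain map, and $\rho\alpha=0$ in degree $d+1$, because tuples with a repeated entry antisymmetrize to zero. For $v\in P_j$, the function
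\[
g\longmapsto g\cdot\gamma\rho\alpha(g^{-1}v)
\]
takes finitely many values, since $c$ moves points by a bounded amount. It therefore defines an element $\Phi(v)\in k^G\otimes P_j$, where $G$ now acts on $k^G$ by left translations. The map $\Phi$ is an equivariant chain map over the inclusion $k\to k^G$, and $\Phi_{d+1}=0$.

Since $k^G\otimes P_\bullet$ is a resolution, $\Phi$ is homotopic to $\iota:v\mapsto1\otimes v$. Write $\iota_d=\Phi_d+\partial s_d+s_{d-1}\partial$ and pass to the quotients $\Omega^d$ and $k^G\otimes\Omega^d$. The term $\partial s_d$ disappears. The map $\Phi_d$ kills $\partial P_{d+1}$, so it gives a map which factors through $k^G\otimes P_d$. The last term gives a map which factors through $P_{d-1}$. Thus the inclusion $\Omega^d\to k^G\otimes\Omega^d$ factors through a projective module, and Theorem~\ref{thm:main} applies with $N=k^G/k$.
\end{proof}

\begin{remark}\label{rem:integral}
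Suppose that $G$ is of type $\FP_\infty$ over $\bbZ$ and that $\cd_\bbQ G\le d$. Let $P_\bullet$ now be a resolution of finite type over $\bbZ G$. The extension $0\to\Omega^{d+1}\to P_d\to\Omega^d\to0$ splits rationally. Since $\Omega^d$ is finitely generated, clearing denominators in a splitting shows that it splits over $\bbZ[1/m]$ for some $m\ge1$. Hence $\cd_{\bbZ[1/m]}G\le d$.
\end{remark}

\subsection{Complexes with finite homology}\label{sub:homology}
\begin{proposition}\label{prop:perfect}
Let $D_\bullet$ be a complex of finitely generated projective $kG$-modules, concentrated in degrees $0,\dots,d$. Assume that $H_0(D)=k$ and that each $H_j(D)$ is finite-dimensional. Let $t$ be the largest degree with $H_t(D)\ne0$. Then $G$ is of type $\FP$ and $\cd_kG\le d-t$.
\end{proposition}

\begin{proof}
Write $H_j=H_j(D)$, $B_j=\partial D_{j+1}$ and $Q_j=D_j/B_j$. Thus $Q_d=D_d$ and $Q_0=k$, and there are exact sequences
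\[
0\to H_j\to Q_j\to B_{j-1}\to0\,,\qquad 0\to B_{j-1}\to D_{j-1}\to Q_{j-1}\to0\,.
\]
Assume that $k$ is of type $\FP_m$, which is true for $m=0$. Tensoring a resolution of $k$ with $H_j$ shows that $H_j$ is of type $\FP_m$. If $Q_j$ is of type $\FP_{m+1}$, the first sequence shows that $B_{j-1}$ is too, and the second that $Q_{j-1}$ is; see~\cite[Prop.~1.4]{Bi}. By descending induction on $j$, the module $k=Q_0$ is of type $\FP_{m+1}$. Hence $G$ is of type $\FP_\infty$.

The part of $D_\bullet$ in degrees $\ge t$ is a projective resolution of $Q_t$. So $A=Q_t\otimes H_t^*$ has projective dimension at most $d-t$. It contains $H_t\otimes H_t^*=\operatorname{End}_k(H_t)$, in which the identity is a non-zero invariant vector. Apply Theorem~\ref{thm:dim}\,(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homology}]
For (1), let $D_\bullet$ be the cellular chain complex of $X$. Its terms are projective because the stabilizers are finite.

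For (2), let $D_\bullet$ be the $\Lambda$-coinvariants of a resolution of $k$ by finitely generated projective $k\Gamma$-modules, of length $\cd_k\Gamma$. Its homology is $H_*(\Lambda;k)$.

For (3), let $X$ be the manifold and $d$ its dimension. Let $b_j$ be the Betti numbers of the universal cover $\widetilde X$, and let $t$ be the last index with $b_t\ne0$. Since $X$ has the homotopy type of a finite complex, $G$ is of type $\FP$ by (1). Let $c_0\le c_1$ be the least and the greatest degree in which $H^*(G;kG)$ is non-zero. The module $\operatorname{Hom}_k(H_j(\widetilde X;k),kG)$ is free of rank $b_j$, so the spectral sequence of the covering reads
\[
E_2^{i,j}\cong H^i(G;kG)^{b_j}\ \Longrightarrow\ H^{i+j}(X;kG)\cong H_{d-i-j}(\widetilde X;k)\,.
\]
The corners $(c_0,0)$ and $(c_1,t)$ survive, and they give the lowest and the highest non-zero degree of the abutment. These degrees are $d-t$ and $d$, and the group in degree $d$ is one-dimensional. Hence $c_0=c_1=d-t$, and $H^{d-t}(G;kG)$ is one-dimensional. For a group of type $\FP$ this is the definition of Poincar\'e duality over $k$.
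\end{proof}

\section{Assembly for periodic cyclic homology}\label{se:HP}

\subsection{Recollections}
The mixed complex of $kG$ splits as $\mathbf C^{\mathrm{fin}}\oplus\mathbf C^{\infty}$, according to whether a conjugacy class has finite or infinite order. By Burghelea~\cite{Bu},
\begin{equation}\label{eq:Bu}
\begin{aligned}
HH_*(\mathbf C^{\mathrm{fin}})&\cong\bigoplus_{[g]\text{ of finite order}}H_*(Z_g;k)\,,\\
HC_*(\mathbf C^{\infty})&\cong\bigoplus_{[g]\text{ of infinite order}}H_*(Z_g/\langle g\rangle;k)\,.
\end{aligned}
\end{equation}
For every group $G$, the $\Fin$-assembly map for the mixed complex is a quasi-isomorphism onto $\mathbf C^{\mathrm{fin}}$; see L\"uck and Reich~\cite[\S\,1]{LR}.

\subsection{The proof}
\begin{proof}[Proof of Theorem~\ref{thm:HP}]
Let $d=\cd_kG$ and let $g$ have infinite order. Let $\Gamma\le Z_g$ be a subgroup of type $\FP_\infty$ containing $g$. Since $\cd_k\Gamma\le d$, it is of type $\FP$. Theorem~\ref{thm:homology}\,(2), with $\Lambda=\langle g\rangle$ and $t=1$, gives $\cd_k(\Gamma/\langle g\rangle)\le d-1$. By hypothesis $Z_g$ is a directed union of such subgroups. Hence $H_j(Z_g/\langle g\rangle;k)=0$ for $j\ge d$.

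This bound does not depend on $g$. By~\eqref{eq:Bu}, the cyclic homology of $\mathbf C^\infty$ vanishes in degrees $\ge d$. The $\lim$--$\lim^1$ sequence for Connes' periodicity operator then gives $HP_*(\mathbf C^\infty)=0$.

It remains to treat $\mathbf C^{\mathrm{fin}}$. The Hochschild homology of the group algebra of a finite group is concentrated in degree zero. So, on $\Or(G,\Fin)$, the diagram of mixed complexes is equivalent to the diagram of vector spaces $HH_0$, with both differentials zero. Let $Y$ be the homotopy colimit of this diagram. It is a mixed complex quasi-isomorphic to $\mathbf C^{\mathrm{fin}}$, and its Connes operator is zero.

With $u$ a variable of degree $-2$, the source of the assembly map for $HP$ is thus $Y\otimes k[u,u^{-1}]$. The map itself is the natural map to the completed complex which computes $HP_*(Y)=HP_*(kG)$. By~\eqref{eq:Bu} the homology of $Y$ lies in degrees $0,\dots,d$, so completion does not change the homology. This proves the equivalence and the formula.
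\end{proof}

\appendix
\section{An invariant form of the Local Lemma}\label{app}

\subsection{The finite case}
Consider finitely many independent random variables and finitely many events, each determined by a specified set of the variables. Let $D\ge2$. Suppose that each event shares variables with at most $D$ events, itself included, and has probability at most $1/(eD)$. As long as some event occurs, select one that does, by any rule, and resample its variables. The theorem of Moser and Tardos~\cite[Thm.~1.2]{MT}, with all weights equal to $1/D$, states that each event is resampled at most $1/(D-1)\le1$ times in expectation.

\subsection{The invariant case}
\begin{proposition}\label{prop:LLL}
Let $G$ be a countable group and let $\bbP$ be a product measure on $\bbR^G$ with identical factors. Let $A\subset\bbR^G$ be a Borel set which depends only on the coordinates in a finite non-empty set $W$. Suppose that $eD\,\bbP(A)\le1$ for some $D\ge\max(2,|WW^{-1}|)$. Then some $G$-invariant Borel probability measure on $\bbR^G$ gives measure zero to every translate $xA$.
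\end{proposition}

\begin{proof}
Call $x,x'\in G$ neighbours if $xW\cap x'W\ne\emptyset$. Each $x$ has at most $D$ neighbours, itself included. Start with a sample $\omega$ of $\bbP$ and proceed in rounds. In each round, every $x$ draws an independent uniform priority in $[0,1]$. If $\omega\in xA$ and $x$ has the highest priority among its neighbours, the coordinates in $xW$ are resampled. The sets resampled in one round are disjoint.

What happens at $x$ during the first $r$ rounds depends only on a finite set of events near $x$. It is therefore unchanged if all other events are discarded. The resulting finite process is an initial part of a run of the Moser--Tardos algorithm, for a suitable selection rule. So the expected number of resamplings at $x$ during the first $r$ rounds is at most $1$, for every $r$.

If $\omega\in xA$ at the start of a round, then $x$ is resampled in that round with conditional probability at least $1/D$. Hence the expected total number of rounds starting with $\omega\in xA$ is at most $D$. Almost surely, then, each event occurs in only finitely many rounds, and each coordinate is eventually constant. The limiting labelling lies in no $xA$. Its law is $G$-invariant, because the procedure is.
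\end{proof}

\end{document}
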